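# Minimal flows on closed manifolds of Euler characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed connected smooth manifold of dimension at least four admits a minimal homeomorphism if and only if its Euler characteristic is zero. In that case it admits a minimal, topologically weakly mixing $C^\infty$ flow. In particular $S^5,S^7,\dots$ carry smooth minimal flows, which disproves Gottschalk's conjecture on odd-dimensional spheres in every dimension except three.

## 1. Introduction

A flow or homeomorphism is *minimal* if all its orbits are dense, and *weakly mixing* if its Cartesian square is topologically transitive.

Foryś, Huang, Li and Oprocha [FHLO] construct weakly mixing, completely scrambled systems and ask which finite-dimensional continua carry them; see [BKO] for later progress. The basic realization problem of this kind, in which the behaviour of *every* orbit is prescribed, is much older: which closed manifolds carry a minimal homeomorphism or a minimal flow?

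**Known results.**

- A homeomorphism of a closed manifold with $\chi\neq0$ has a periodic point (Fuller [Fu]).
- A closed connected manifold with a smooth locally free circle action has a minimal diffeomorphism. Suitable actions of $\mathbb T^2$, for instance free ones, give minimal flows. These results are due to Fathi and Herman [FH], building on Anosov and Katok [AK]. Other examples come from special structures such as homogeneous spaces and skew products [GW].
- If $\chi=0$ and the dimension is at least four, there is a smooth flow whose only minimal sets are finitely many tori (Wilson [Wi]).

The classification is recorded as open in every dimension above two in [BCF]. Gottschalk's conjecture (see [Go, CG]) is that no odd-dimensional sphere other than the circle carries a minimal flow.

**New results.**

**Theorem A.** *Let $M$ be a closed connected smooth manifold of dimension $n\ge4$. The following are equivalent.*

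1. *$\chi(M)=0$.*
2. *$M$ admits a minimal homeomorphism.*
3. *$M$ admits a $C^\infty$ flow whose time-$t$ map is minimal and weakly mixing for every $t\ne0$.*

**Corollary B.** *Every closed connected smooth manifold of odd dimension at least five admits a minimal $C^\infty$ flow. In particular $S^{2k+1}$ does for all $k\ge2$.*

**Corollary C.** *Let $M$ satisfy the conditions of Theorem A, and let $P\subset M$ be finite and nonempty. There is a topologically mixing $C^\infty$ diffeomorphism of $M$ that fixes $P$ pointwise and for which every other two-sided orbit is dense. In particular, $\mathbb R^n$ and $\mathbb R^n\setminus\{0\}$ admit minimal diffeomorphisms for odd $n\ge5$.*

In these dimensions the last statement answers Ulam's Problem 115 of the Scottish Book, read for two-sided orbits. For $n=2$ the answer is negative [BM, LY]. When $P$ is a point, the diffeomorphism is proximal and has a dense Mycielski invariant $\delta$-scrambled set, by [FHLO, Proposition 3.1 and Theorem C].

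The method does not apply in dimension three, and we make no claim about $S^3$.

**Outline.** We use Wilson's mirror-symmetric plugs to build *models*, flows in which every orbit converges to one of two families of invariant 2-tori, $N_+$ and $N_-$. We show that every model is a limit of conjugates of models whose tori pass through a prescribed open set. Baire's theorem then finishes the proof, as in [FH].

The approximation has three ingredients.

- $N_+$ can be dragged along certain orbits running from $N_+$ to itself (§4).
- The property of being reachable by $N_+$ propagates along continuous families of orbits (§5).
- The plugs can be placed so that it propagates everywhere (§2). This resembles the absence of sink discs in T. Li's branched surfaces [Li].

**Notation.** Until §7 we assume $\chi(M)=0$. Put $m=n-1\ge3$, $\ell=n-3\ge1$ and $\mathbb T=\mathbb R^2/\mathbb Z^2$. Let $K\subset\mathbb R^\ell$ be the closed unit ball and $B_0$ the open ball of radius $1/2$. A vector $\omega\in\mathbb R^2$ also denotes the field $\omega_1\partial_{\theta_1}+\omega_2\partial_{\theta_2}$. We write $e^\xi$ for the time-one map of a field $\xi$. All vector fields are smooth, and we use the $C^\infty$ topology.

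## 2. A special cross-section

A *section* of a nonsingular field $X_0$ is a compact hypersurface with boundary $S$, transverse to $X_0$, whose interior meets every orbit. By compactness, the gaps between visits to $\operatorname{int}S$ are bounded.

A *chord* is a nontrivial orbit segment that meets $S$ exactly in its two ends. Its initial end is its *floor* and its final end is its *ceiling*.

A chord $c$ *leads to* a chord $c_1$ if there is a continuous family of orbit segments $c_s$, $0\le s\le1$, such that $c\subset c_0$ and $c_s$ is a chord for $s>0$. We extend this relation by transitivity. Thus a chord may slide, and it becomes longer when an end falls off $\partial S$. No new sheet may cut into it.

**Proposition 2.1.** *There are a nonsingular field $X_0$ on $M$, an embedded "core"*
$$C=\mathbb T\times\overline B_0\times\mathbb R/12\mathbb Z\ni(\theta,y,t)$$
*on which $X_0=\partial_t$, and a section $S=A_0\sqcup A_6$, with the following properties.*

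*(a) $A_i\cap C=\{t=i\}$, and the coordinates $(\theta,y)$ extend to a diffeomorphism $A_i\cong\mathbb T\times K$.*

*(b) For a dense set of $x\in M\setminus C$, the chord through $x$ leads to a chord in $\partial C$ running from $t=0$ to $t=6$. It also leads to one running from $t=6$ to $t=12$. All intermediate chords lie in $M\setminus C$.*

### Step 1: a section satisfying (a)

Start with any nonsingular field. Inside a flow box choose $S^1\times D^{m-1}\times[-1,1]$, with the field along the last factor. Replace the field by a nonvanishing combination of this direction and the circle direction, unchanged near the boundary and purely circular on $S^1\times(\text{an $m$-ball})$.

Since $m\ge3$, that ball contains a copy of $\mathbb T\times K$. This gives $C$ and the initial hypersurfaces $A_i=\mathbb T\times K\times\{i\}$. By the Kupka–Smale theorem in the Whitney topology [Pe], we may perturb the field on $M\setminus C$ so that it has only countably many closed orbits there. Call the result $X_0$.

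Every orbit passing near $C$ meets $\operatorname{int}A_0$. Choose finitely many small transverse discs whose interiors meet the remaining orbits. They can be made disjoint from each other and from $A_0\cup A_6\cup C$: add them one at a time, replacing each by finitely many smaller discs pushed slightly along the flow.

Join each disc to $\partial A_0$ by a thin transverse band in $M\setminus C$. This is possible because a generic arc is nowhere tangent to $X_0$, every component of $M\setminus C$ meets $\partial A_0$, and any sheet can be passed by going around its boundary. Boundary sum with a disc preserves (a). We now have a section $S$.

Perturb $S$ near its boundary, using the multijet transversality theorem [GG, II.4.13], so that:

- $\partial S$ meets no closed orbit;
- at distinct points of $\partial S$ on one orbit, the tangent spaces of $\partial S$, transported to $TM/\mathbb RX_0$ at a common point, are hyperplanes in general position.

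### Step 2: chambers and walls

The *window* of $p\in M\setminus C$ is its orbit segment between the last visit to $\operatorname{int}S$ strictly before $p$ and the first strictly after $p$. Along a window there are flow-box coordinates $(u,t)$ in which $S$ consists of full horizontal sheets and horizontal half-sheets $\{u_j\ge0\}$. Different half-sheets use different coordinates $u_j$.

A *chamber* is a component of the space of chords in $M\setminus C$ with both ends in $\operatorname{int}S$. It is a connected $m$-manifold. By the local description and compactness, there are finitely many chambers.

A window with exactly one point of $\partial S$ defines a *wall*. On one side the chords belong to a *long* chamber $b$. On the other side the half-sheet cuts them in two. If $g$ is either of the two resulting *short* chambers, we call $(b,g)$ an *adjacent pair*. Chords of $g$ lead to chords of $b$.

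Removing $S$ does not disconnect any component of $M\setminus C$, since each component of $S\setminus C$ meets $\partial S$. The windows containing two or more points of $\partial S$ fill a set of codimension two. A generic path therefore shows that every chamber is joined, by chains of adjacent pairs, to chambers next to $\partial C$ of both kinds required in (b).

It remains to modify $S$ so that adjacent pairs can also be traversed from $b$ to $g$.

### Step 3: boxes and arcs

For each adjacent pair $(b,g)$ choose an orbit in a corresponding wall that meets $\partial S$ only once. Use different orbits for different pairs. Around these orbits choose disjoint flow boxes, with round bases and coordinates
$$(z,w,t)\in\mathbb C\times\mathbb R^{m-2}\times[-5,5].$$
Reversing the direction of $t$ if necessary, we arrange that in each box:

- $S$ consists of full sheets at $t=-5,0,5$ and a half-sheet $\{\operatorname{Re}z\ge R,\ t=-4\}$, where $R>0$;
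- the chords from $-5$ to $0$ belong to $b$, and those from $-5$ to $-4$ belong to $g$.

For each box choose an arc $\gamma$ in $S\setminus C$ that starts at the origin, leaves the box along the positive $w_1$-axis, and continues to $\partial S$. Prolong it slightly in an extension of the hypersurface. The arcs are disjoint and otherwise avoid the boxes.

Since $m\ge3$, general position lets us assume three things. The arcs avoid closed orbits. The window of a point on an arc contains no other point of any arc, and at most one point of $\partial S$. The arcs cross the resulting walls transversally.

Choose thin tubes around the arcs in the extended hypersurface, such that no window joins two points of the tubes. Give them coordinates $(\sigma,v)$, $v\in\mathbb R^{m-1}$, in which $\gamma=\{v=0\}$ and the walls and $\partial S$ are level sets of $\sigma$. Inside the box let $\sigma=w_1$ and $v=(z,w_2,\dots)$.

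Multiply all base coordinates by a large constant. We may then assume that $R$, the tube radii and the lengths of the prolongations exceed $20$. Extend $t$ along each tube to a thin collar $|t|\le1$ that meets no other sheet.

### Step 4: the modification

Put $D_r=\{|z|\le r,\ w=0\}$. In the box and tube coordinates define
$$\Delta=\{\operatorname{dist}(\cdot,\gamma\cup D_6)<1\},\qquad \Omega=\{\operatorname{dist}(\cdot,\gamma\cup D_3)\le2\}.$$
Remove $\Delta$ from the sheet at height $0$. Add the two discs $\Omega^\pm=\Omega\times\{\pm1\}$ and the helical disc
$$H=\{(re^{i\vartheta},\,w,\,2+\vartheta/10):\ 3\le r\le8,\ |w|\le2,\ 0\le\vartheta\le2\pi+1\}.$$
Attach them by three very thin transverse bands. Here $e_1$ is the first basis vector of $\mathbb R^{m-2}$.

- $F_1$ leaves the end $\vartheta=0$ of $H$ at $(z,w)=(6,0)$. It follows $(6e^{i\vartheta},0)$ from $\vartheta=0$ to $\vartheta=-1$, descending through the hole from height $2$ to height $-4$. It then runs in the positive real $z$-direction to the half-sheet.
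- $F_2$ leaves $\Omega^-$ at $(2,10e_1)$ and runs in the positive real $z$-direction, descending to the half-sheet.
- $F_3$ leaves $\Omega^+$ at $(-2,10e_1)$, passes over $(-6,10e_1)$, and rises to join $H$ at $(-6,2e_1)$.

Round the corners. Away from the bands, keep the $w$-slices of $H$ and the $v$-slices along the tubes round. Call the result $S'$.

We have removed balls meeting $\partial S$ in discs, and taken boundary sums with discs. So (a) still holds. Moreover
$$\overline\Delta\setminus\operatorname{int}\Omega\subset\{4<|z|\le7,\ |w|\le1\}.$$
Thus every orbit through $\overline\Delta$ meets the interior of $\Omega^+$ or of $H$, and $S'$ is a section.

### Step 5: verification of (b)

Call a chord of $S'$ *old* if it is a chord of $S$, and *new* otherwise. Every new chord has an end on an added piece. The *shadow* of a piece is its projection along the flow.

**(i) The old chords in each chamber form a path-connected set.** Outside the boxes, the lost chords form tubes around properly embedded arcs. Below height $0$ in a box they form $\Delta\cup\Omega$ together with the shadows of $F_1$ and $F_2$. Above height $0$ they form the shadow of $\Omega^+\cup H\cup F_3$. In both cases this is a ball with thin tubes attached. So we have deleted a regular neighbourhood of a graph, which does not disconnect a manifold of dimension $m\ge3$.

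**(ii) For each adjacent pair, old chords of $b$ and of $g$ lead to each other.** The passage from $g$ to $b$ survives away from the bands.

For the converse, let $\mathcal E$ be the family of chords with floor at height $-5$ and ceiling on $H\cup F_1$. They lie over the solid torus $\Delta\setminus\Omega$ and over the shadow of $F_1$. A ceiling on $H$ can slide, avoiding the thin shadow of $F_1$, to the centre of the end $\vartheta=0$. From there it slides along $F_1$ to the half-sheet. So every chord of $\mathcal E$ leads to $g$.

An old chord of $b$ leads into $\mathcal E$: move its ceiling over the edge $|z|=7$, $w=0$ of the hole, away from $F_1$.

**(iii) Every new chord leads to an old one.** The following cases are exhaustive.

1. *The floor is on $\Omega^-$ or the ceiling is on $\Omega^+$.* The chord lies in $\Omega\times[-1,1]$. Move it within $\Omega$ until the sheet at height $0$ is absent, so that it joins $\Omega^-$ to $\Omega^+$. Follow $\gamma$ through the slit $\Delta$ and past $\partial S$. Then leave $\Omega$.
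2. *Outside the boxes, the ceiling is on $\Omega^-$ or the floor is on $\Omega^+$.* Increase $|v|$ with $\sigma$ fixed until the chord leaves $\Omega$. No wall is crossed.
3. *An end is on $F_2$ or $F_3$.* Move sideways off the band.
4. *The floor is on $F_1$.* Follow the band back to the hole. The ceiling can only rise, from height $0$ to $H$. Moving sideways off the band then gives a chord of $\mathcal E$. Chords of $\mathcal E$ were treated in (ii).
5. *An end is on $H$, and the chord has not yet been treated.* Increase $|w|$ with $z$ fixed, avoiding the bands. Ends can fall off $H$ or $\Omega^+$, and these pieces never reappear. If the floor drops to height $-5$, we are in $\mathcal E$. Otherwise we reach an old chord from height $0$ to height $5$.
6. *In a box, the chord joins height $-5$ to $\Omega^-$, or $\Omega^+$ to height $5$.* Slide it to the tube around $\gamma$ and leave that tube sideways.

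For a dense set of starting chords, the old chord obtained belongs to a chamber. Now (i), (ii) and Step 2 give (b) for $S'$. Rename it $S$. ∎

## 3. Models

Fix the data of Proposition 2.1. For an open ball $B$ slightly larger than $K$, put
$$V=B\times\big((-2,2)\cup(4,8)\big)\ \cup\ B_0\times\mathbb R/12\mathbb Z\ \subset\ \mathbb R^\ell\times\mathbb R/12\mathbb Z .$$
Thin flow collars of $A_0$ and $A_6$ extend the core coordinates to an embedding of $\mathbb T\times\overline V$ in $M$, with $A_i=\mathbb T\times K\times\{i\}$. After a time change, $X_0=\partial_t$ on $W=\mathbb T\times V$. Every chord in $M\setminus C$ contains a point outside $\overline W$.

Define
$$K_+=(K\times\{1,5\})\cup(\{0\}\times[1,5]),\qquad K_-=(K\times\{7,11\})\cup(\{0\}\times[7,11]).$$
Put $N_\pm=\mathbb T\times K_\pm$ and $N=N_+\cup N_-$. The reflection $t\mapsto-t$ preserves $V$ and exchanges $K_+$ and $K_-$. "Even" and "odd" refer to this reflection.

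A *model* is a field $X$ equal to $X_0$ outside a compact subset of $W$, and of the form
$$X=\rho(y,t)\,\partial_t+\omega(y,t)$$
on $W$, where:

- $\rho\ge0$ is even, vanishes exactly on $K_+\cup K_-$, and is flat there;
- $\omega:V\to\mathbb R^2$ is odd and equals a constant $\alpha\ne0$ near $K_+$.

Models exist and are nonsingular.

An orbit entering either collar with $y\notin K$ crosses it. Its total rotation $\int\omega/\rho\,dt$ vanishes by symmetry, so it leaves where the $X_0$-orbit leaves. An orbit entering with $y\in K$ converges to $N$. Two consequences hold for every model.

**(M1)** Every forward orbit converges to $N$.

**(M2)** For a chord in $M\setminus\operatorname{int}C$, all its points outside $W$ lie on a single orbit of the model.

**Definition.** A point $x$ is *reachable* for a model $X$ if the following holds for all neighbourhoods $U$ of $x$ and $\mathcal U$ of $X$. There are a model $X'$, a smooth function $\lambda>0$, and a diffeomorphism $h$ fixing $N_-$ pointwise, such that
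$$\lambda h_*X'\in\mathcal U\quad\text{and every $X'$-orbit in $N_+$ meets }h^{-1}(U).$$

The set $R(X)$ of reachable points is closed. It is $X$-invariant, because finite-time flows depend continuously on the field. Let $\mathcal R=\bigcap_XR(X)$, the intersection over all models. We shall prove that $\mathcal R=M$.

**Preparation.** Both approximation arguments start in the same way. Let a model $X$, an open neighbourhood $\mathcal U$ of it, and a small $\delta>0$ be given.

By a small odd change of $\omega$ in the $\delta$-neighbourhood of $K_+\cup K_-$, give $\alpha$ rational slope. After a linear change of coordinates on $\mathbb T$, we have $\alpha=(a,0)$ with $a>0$. Decrease $\delta$ so that $\omega=\pm\alpha$ on the $\delta$-neighbourhood of $K_\pm$.

Take an even cutoff $\chi_0:V\to[0,1]$ that is $0$ near $K_+\cup K_-$, is $1$ outside the $\delta$-neighbourhood, and has $C^r$ norms $O(\delta^{-r})$. Put $\chi=\exp(1-1/\chi_0)$, with $\chi=0$ where $\chi_0=0$. Flatness gives $(1-\chi)\rho\to0$ as $\delta\to0$. Fix $\delta$ so small that
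$$X^\chi:=\chi\rho\,\partial_t+\omega\in\mathcal U .$$
The exponential form of $\chi$ gives
$$|\partial^j\chi|\le C_{j,\eta}\,\chi^{1-\eta}\qquad\text{for every multi-index $j$ and every }0<\eta<1.\tag{3.1}$$
Let $G$ be the interior of $\{\chi=0\}$. It is a neighbourhood of $K_+\cup K_-$.

## 4. Dragging the tori

**Proposition 4.1.** $\mathbb T\times\overline B_0\times[1,5]\subset\mathcal R$.

*Proof.* Since $\mathcal R$ is closed, it suffices to treat $x=(\theta^*,y^*,t^*)$ with $0<|y^*|<1/2$ and $1<t^*<5$. Given $X$, $U$ and $\mathcal U$, carry out the Preparation.

**A family of models.** Choose an odd function $\beta$, supported in $G$ and equal to $1$ near $K_+$. For $0<\varepsilon<1$ put
$$Z=\rho\,\partial_t+(\omega_2+\beta)\partial_{\theta_2},\qquad \lambda_\varepsilon=\chi+\varepsilon(1-\chi),\qquad X_\varepsilon=\lambda_\varepsilon Z+\omega_1\partial_{\theta_1}.$$
We have $\omega_2=0$ wherever $\chi\neq1$. So $X_\varepsilon$ is a model, with rotation vector $(a,\varepsilon)$ on $N_+$. We regard $Z$ as a field on the quotient $S^1_{\theta_2}\times V$. It does not depend on $\varepsilon$.

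**A flow box for $Z$.** Consider the compact connected set
$$\Gamma=(\{\theta_2^*\}\times K_+)\cup\{(\theta_2^*,sy^*,t^*):0\le s\le1\}.$$
It lies in a hypersurface transverse to $Z$. Near the first part take $\theta_2=\theta_2^*$. Along the arc take $\theta_2-\theta_2^*+\mu(y)(t-t^*)=0$, where $\mu\ge0$ vanishes near $0$. Transversality along the arc follows from $\omega_2+\beta+\mu\rho>0$, which holds if $\mu$ is large enough away from $0$.

For $s>0$, the $Z$-orbit through the corresponding point of the arc has $y=sy^*$, and $t$ increases along it from $1$ to $5$. These orbits are mutually disjoint and miss $S^1\times K_+$. Both ends of each lie in $S^1\times G$, and for small $s$ the whole orbit does.

Choose a smooth function $T>0$ on the hypersurface that is small near $\{\theta_2^*\}\times K_+$ and is large once $s$ leaves that small range. The segments $\{Z^\sigma(p):|\sigma|\le T(p)\}$, $p\in\Gamma$, are then disjoint embedded arcs with ends in $S^1\times G$.

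For a small connected neighbourhood $D$ of $\Gamma$ in the hypersurface, we obtain an embedded flow box $D\times[-1,1]\ni(p,\tau)$, with $Z=\nu\partial_\tau$ and $\nu>0$. For some $\tau_0<1$, the *end layers* $|\tau|\ge\tau_0$ lie in $S^1\times G$. On this box $\omega_1=a$ wherever $\chi\ne1$.

**A diffeomorphism of the quotient.** The set $K_+$ can be compressed into an arbitrarily small ball within any of its neighbourhoods, by contracting first $y$ and then $t$. Since $D$ is connected, there is an isotopy $\varphi_s$ of $D$, supported in a compact set $E$, such that $\varphi_0=\mathrm{id}$ and $\varphi_1$ maps $\{\theta_2^*\}\times K_+$ into the projection of $U$.

Fix $\tau_1\in(\tau_0,1)$ and put $J=[-\tau_1,\tau_1]$. Let $b(\tau)$ be a cutoff supported in $J$ and equal to $1$ on $[-\tau_0,\tau_0]$. Define
$$g(p,\tau)=(\varphi_{b(\tau)}(p),\tau),\qquad \Xi=g_*\partial_\tau .$$
Then $\Xi=\partial_\tau$ outside the end layers, so $\chi\,\Xi=\chi\,\partial_\tau$.

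**Matching the rotation in $\theta_1$.** To lift $g$, we adjust speeds so that corresponding orbits acquire the same total rotation in the box.

For a large constant $\Lambda$, choose a smooth $\kappa\ge1$, equal to $\Lambda$ on $E\times J$ and to $1$ outside a compact subset of $D\times(-1,1)$. Put
$$\tilde\lambda=\chi+\varepsilon\kappa(1-\chi),\qquad c=\frac{\omega_1}{\nu\lambda_\varepsilon},\qquad \tilde c=\frac{\omega_1}{\nu\tilde\lambda},\qquad d_\varepsilon(p)=\varepsilon\int_{-1}^1(c-\tilde c\circ g)(p,\tau)\,d\tau .$$
The functions $d_\varepsilon$ are supported in a fixed compact subset of $D$. We need two facts about them.

*First, $d_\varepsilon\ge0$ if $\Lambda$ is large and $\varepsilon$ is then small.* Off $E\times J$ we have $g=\mathrm{id}$ and $\tilde c\le c$. On $E\times J$ we have $\tilde\lambda\ge\varepsilon\Lambda$ as soon as $\varepsilon\Lambda\le1$. Hence, for $p\in E$,
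$$\varepsilon\int_J\tilde c\circ g\,d\tau\le C_1/\Lambda .$$
On the other hand, $\varepsilon c=a/\nu$ in the end layers, and $c$ can be negative only where $\lambda_\varepsilon=1$. Hence
$$\varepsilon\int_Jc\,d\tau\ge c_0-C_1\varepsilon .$$
The positive constants $c_0$ and $C_1$ are independent of $\Lambda$ and $\varepsilon$. This proves the claim. Fix such a $\Lambda$ and $\kappa$.

*Second, $\|d_\varepsilon\|_{C^r}=O(\varepsilon^{-\eta})$ for all $r$ and all $\eta>0$.* Let $f$ be $\lambda_\varepsilon$ or $\tilde\lambda$. Then $f\ge\max(\chi,\varepsilon)$, so (3.1) gives $|\partial^jf|\le C_{j,\eta}\,\varepsilon^{-\eta}f$. Since $\varepsilon/f\le1$ and $\eta$ is arbitrary, every derivative of $\varepsilon/f$ is $O(\varepsilon^{-\eta})$. All other data in $d_\varepsilon$ are independent of $\varepsilon$, which proves the claim.

Choose $q(\tau)\ge0$ with integral $1$, supported in $(-1,-\tau_1)$ and so near $-1$ that $\kappa=1$ there. Define $\hat\lambda>0$ by
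$$\frac1{\hat\lambda}=\frac1{\tilde\lambda}+\frac{\nu\,d_\varepsilon\,q}{a\,\varepsilon}.$$
Put $\widehat X=\hat\lambda\nu\,\Xi+\omega_1\partial_{\theta_1}$ over the box, and $\widehat X=X_\varepsilon$ elsewhere.

On the support of $q$ we have $\hat\lambda=\varepsilon/(1+\nu d_\varepsilon q/a)$, which tends to $0$ in $C^\infty$ by the two facts. Elsewhere $\hat\lambda=\tilde\lambda$. Thus $\hat\lambda\to\chi$, and
$$\widehat X\longrightarrow\chi Z+\omega_1\partial_{\theta_1}=X^\chi\in\mathcal U\qquad(\varepsilon\to0).$$

**The conjugacy.** Let $\hat c=\omega_1/(\nu\hat\lambda)=\tilde c+d_\varepsilon q/\varepsilon$. By construction $\int_{-1}^1(\hat c\circ g-c)\,d\tau=0$ for every $p$. So
$$u(p,\tau)=\int_{-1}^\tau(\hat c\circ g-c)(p,\tau')\,d\tau'$$
has compact support in the interior of the box.

The map $h(\theta_1,p,\tau)=(\theta_1+u(p,\tau),\,g(p,\tau))$ therefore extends by the identity to a diffeomorphism of $M$ fixing $N_-$. It carries $\partial_\tau+c\,\partial_{\theta_1}$ to $\Xi+\hat c\,\partial_{\theta_1}$. Hence $\widehat X$ is a positive multiple of $h_*X_\varepsilon$.

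For each $v\in K_+$, the torus $h(\mathbb T\times\{v\})$ contains the whole $\theta_1$-circle over $\varphi_1(\theta_2^*,v)$, so it meets $U$. Take $\varepsilon$ small with $\varepsilon/a$ irrational. Every $X_\varepsilon$-orbit in $N_+$ is then dense in its torus, and so meets $h^{-1}(U)$. ∎

## 5. Sliding along families of orbits

We show that small perturbations near $N$ can rearrange the incoming and outgoing orbits in a prescribed way. A rearrangement that commutes with the fast rotation can simply be performed slowly. A general one requires changing the slope of the rotation many times. The next lemma makes the number of changes independent of their size.

For $L\subset\mathbb R^\ell$ open, let $\mathcal D(L)$ be the group of finite products of time-one maps of compactly supported fields on $\mathbb T\times L$. Given an integer $Q\ge1$, a field has *type 0* if it is invariant under translations of $\mathbb T$ in the direction $(1,0)$. It has *type 1* if it is invariant in the direction $(1,1/Q)$.

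**Lemma 5.1.** *Every $\varphi\in\mathcal D(L)$ is a $C^\infty$ limit, with supports in a fixed compact set, of maps $\psi$ with the following property. There is a finite sequence of types, depending only on $\psi$, such that for every $Q$ we can write $\psi=e^{\xi_1}\cdots e^{\xi_r}$ with compactly supported fields of those types.*

*Proof.* Work over an open set $L_1\Subset L$ containing the $y$-supports of the fields defining $\varphi$. Consider two kinds of fields:

- fields $\xi$ independent of $\theta_1$ and supported in $\{\theta_2\in I\}$, where $I$ is a proper closed arc;
- fields $\zeta=f(\theta_1)v(y)$, where $v$ is a compactly supported field on $L_1$.

Let $\mathcal G$ be the group generated by the maps $e^\zeta e^\xi e^{-\zeta}$.

*Elements of $\mathcal G$ have the stated property.* Choose a smooth $u:S^1\to\mathbb R$ with $u(\theta_2)\equiv\theta_2\pmod1$ on $I$. Let $g$ be the time-one map of $Qu(\theta_2)\partial_{\theta_1}$, cut off in $y$ outside the support of $v$. This field has type 0. The field $\zeta_Q=f(\theta_1-Q\theta_2)v(y)$ has type 1.

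The maps $g^{-1}e^{\zeta_Q}g$ and $e^\zeta$ both preserve $\theta_2$, and they agree on $\{\theta_2\in I\}$. Therefore
$$e^\zeta e^\xi e^{-\zeta}=g^{-1}e^{\zeta_Q}g\;e^\xi\;g^{-1}e^{-\zeta_Q}g .$$
There are seven factors, and their types do not depend on $Q$.

*The closure of $\mathcal G$ contains $\varphi$.* Let $\mathfrak g$ be the set of fields supported over $\overline{L_1}$ whose flows lie in $\overline{\mathcal G}$. It is a closed linear space, by the product formula $e^{\xi+\xi'}=\lim_j(e^{\xi/j}e^{\xi'/j})^j$, which holds in $C^\infty$. It contains $(e^{s\zeta})_*\xi$ for all $s$, and hence contains $[\zeta,\xi]$.

Write $\partial=\partial_{y_1}$, cut off outside the $y$-support of $\xi$. A direct computation gives
$$[f\partial,\ y_1\xi]-[fy_1\partial,\ \xi]=f\cdot\big(\xi+dy_1(\xi)\,\partial\big).$$
The map $\xi\mapsto\xi+dy_1(\xi)\partial$ is a bijection of our class of fields $\xi$. So every $f(\theta_1)\xi$ belongs to $\mathfrak g$. By a partition of unity in $\theta_2$ and Fourier expansion in $\theta_1$, so does every compactly supported field on $\mathbb T\times L_1$. ∎

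**Lemma 5.2.** *Let $L_0\Subset L$ be bounded open sets and let $\alpha=(a,0)$ with $a>0$. Let $\mathcal V$ be a neighbourhood of $0$ among fields on the slab $\mathbb T\times\overline L\times[0,1]\ni(\theta,y,s)$. For every sufficiently small $\varepsilon_0>0$ and all $\varphi^1,\varphi^2\in\mathcal D(L_0)$, there are $\rho'(y,s)>0$ and $\omega'(y,s)$ with the following properties.*

*(a) $(\rho',\omega')=(\varepsilon_0,\alpha)$ near the boundary of the slab, and $\rho'\partial_s$ and $\omega'-\alpha$ lie in $\mathcal V$.*

*(b) For each $i$ and each of the two fields $Y=\rho'\partial_s\pm\omega'$, there is a diffeomorphism $h$ that preserves $s$ and has compact support in $\mathbb T\times L_0\times[0,1)$, such that $h|_{s=0}=\varphi^i$, $h_*Y=Y$ near $s=0$, and $h_*Y-Y\in\mathcal V$.*

*Proof.* Fix a cutoff $\sigma_0(y)$ supported in $L$ and equal to $1$ on $L_0$. Fix a cutoff $\sigma_1(s)$ supported in $(1/3,1)$ and equal to $1$ on $[1/2,3/4]$. We shall take
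$$\rho'=\varepsilon_0+(\varepsilon-\varepsilon_0)\sigma_0\sigma_1,\qquad \omega'=\big(a,\ a\,\sigma_0(y)\sigma_2(s)/Q\big),$$
where $0<\varepsilon\le\varepsilon_0$ and $\sigma_2$ is supported in $(1/2,3/4)$. For small $\varepsilon_0$ we have $\rho'\partial_s\in\mathcal V$, whatever $\varepsilon$ is.

Over $L_0$, both $\rho'$ and $\omega'$ depend only on $s$. Let $T_s$ be translation of $\mathbb T$ by $\pm\int_0^s\omega'/\rho'$. Given an isotopy $\varphi_s$ from $\varphi^i$ to the identity, constant near both ends, define $h$ on the level $s$ to be $T_s\varphi_sT_s^{-1}$. Then
$$h_*Y-Y=\rho'(s)\,(T_s)_*\big(\dot\varphi_s\circ\varphi_s^{-1}\big).\tag{5.1}$$
Make the remaining choices in the following order.

1. On $[0,1/3]$, both $\rho'$ and $T_s$ are already determined by $\varepsilon_0$. Choose $\psi^i$ from Lemma 5.1 so close to $\varphi^i$ that an isotopy from $\varphi^i$ to $\psi^i$ on this interval makes (5.1) as small as required.
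2. Assign pairwise disjoint closed subintervals of $(1/2,3/4)$, in order, to the factors of $\psi^1$ and $\psi^2$. Choose $\sigma_2$ equal on each subinterval to the type, $0$ or $1$, of its factor. This choice does not involve $Q$.
3. Choose $Q$ so large that $\omega'-\alpha\in\mathcal V$. Fix the corresponding factorizations $\psi^i=e^{\xi_1}\cdots e^{\xi_r}$.
4. On the subinterval assigned to $\xi_j$, put $\varphi_s=e^{(1-b_j(s))\xi_j}e^{\xi_{j+1}}\cdots e^{\xi_r}$, where $b_j$ rises from $0$ to $1$ and is constant near the ends. Keep the isotopy constant on the rest of $[1/3,1]$.

On the subinterval assigned to $\xi_j$, the translation $T_s$ moves in a direction that preserves $\xi_j$. So (5.1) equals $-\varepsilon b_j'(s)$ times a translate of $\xi_j$ that is independent of $s$. Translation does not change $C^r$ norms. Choosing $\varepsilon$ small, last of all, finishes the proof. ∎

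For $t_0\in\{1,5,7,11\}$, call $\mathbb T\times(K\setminus\{0\})\times\{t_0+\frac12\}$ an *exit level* and $\mathbb T\times(K\setminus\{0\})\times\{t_0-\frac12\}$ an *entrance level*. A *link* for a model $X$ is a continuous family $\gamma_s$, $0\le s\le1$, of compact $X$-orbit segments running from an exit level to an entrance level.

**Proposition 5.3.** *If $(\gamma_s)$ is a link for $X$ and $\gamma_1$ contains a point of $\mathcal R$, then $\gamma_0\subset R(X)$.*

*Proof.* Let $p_s$ be the initial point of $\gamma_s$. Fix open neighbourhoods $U$ of $p_0$ and $\mathcal U$ of $X$. The union of the segments is compact and disjoint from $N$. Carry out the Preparation with $\delta$ so small that this union misses the closed $\delta$-neighbourhood of $N$.

For small $\delta_1>0$ put
$$L_0=\{\delta_1<|y|<1+\delta_1\},\qquad L=\{\delta_1/2<|y|<1+2\delta_1\}.$$
Consider the eight slabs
$$\{y\in\overline L,\ \ \delta_1\le\pm(t-t_0)\le2\delta_1\},\qquad t_0\in\{1,5,7,11\}.$$
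They are disjoint from $N$. For small $\delta_1$ they lie in $\mathbb T\times G$, and $L_0$ contains the $y$-coordinates of the ends of all the $\gamma_s$. Note that $L_0$ extends beyond $\partial K$, so ends over $\partial K$ are allowed. On each slab use the coordinate $s=2-|t-t_0|/\delta_1$, and call $s=0$ its outer face.

Let $\sigma$ be an even cutoff supported in $G\setminus(K_+\cup K_-)$ and equal to $1$ near the slabs. Define a model $X_1=\rho_1\partial_t+\omega$ by
$$\rho_1=\chi\rho+\varepsilon_0\delta_1\big((1-\sigma)(1-\chi)\rho+\sigma\big).$$
It tends to $X^\chi$ as $\varepsilon_0\to0$, and on the slabs it equals $\pm\varepsilon_0\partial_s\pm\alpha$. Choose $\mathcal V$, and then $\varepsilon_0$, so small that Lemma 5.2 applies and all the modifications below stay in $\mathcal U$.

Prolong the segments $\gamma_s$ along $X_1$, backward and forward, to the outer faces of the adjacent slabs. Distinct points $p_s$ lie on distinct orbits, because their backward orbits converge directly to $N$. So a small connected neighbourhood $O$ of $\{p_s:0\le s\le1\}$, in the hypersurface $t=\text{const}$, sweeps out an embedded flow box between these two outer faces. This box meets the slabs only at its ends, and those ends lie over $L_0$.

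Choose a product $\varphi$ of time-one maps of compactly supported fields on $O$, with $\varphi(p_1)=p_0$. Transporting $\varphi$ to the two ends gives $\varphi^1,\varphi^2\in\mathcal D(L_0)$.

Apply Lemma 5.2, and insert the same functions $\rho',\omega'$ in all eight slabs with the appropriate signs. The symmetry is preserved, so the result is a model $X'$. It agrees with $X_1$ outside the slabs.

Define $h$ to be $\varphi\times\mathrm{id}$ in the flow box, using flow time as the last coordinate near both ends. In the two adjacent slabs let $h$ be given by Lemma 5.2(b). Elsewhere let $h$ be the identity.

Then $h$ is a diffeomorphism that fixes $N$ and sends $p_1$ to $p_0$. Outside the slabs it preserves the oriented orbit foliation of $X'$. Inside them, $h_*X'$ is close to $X'$ and equals it near their boundaries. So $\lambda h_*X'\in\mathcal U$ for a suitable $\lambda>0$.

The segment $\gamma_1$ is also an $X'$-orbit segment, and it meets $\mathcal R\subset R(X')$. Hence $p_1\in R(X')$. Apply the definition of reachability to $X'$, with the neighbourhoods $h^{-1}(U)$ of $p_1$ and $\{Y:\lambda h_*Y\in\mathcal U\}$ of $X'$. Composing the two conjugacies shows that $p_0\in R(X)$. ∎

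## 6. Proof of Theorem A

**Proposition 6.1.** $\mathcal R=M$.

*Proof.* Call a chord in $M\setminus\operatorname{int}C$ *good* if one of its points outside $W$ lies in $\mathcal R$. By (M2), all its points outside $W$ then do. By Proposition 4.1, the chords in $\partial C$ from $t=0$ to $t=6$ are good.

Suppose a chord $c\subset M\setminus C$ leads to a good chord $c_1$ through a single family $(c_s)$. For every model, each compact subfamily with $s>0$ determines a link, whose segments contain the points of the corresponding chords outside $W$. By Proposition 5.3, every $c_s$ with $s>0$ is good. A point of $c\setminus\overline W$ is a limit of points of these chords outside $W$. Since $\mathcal R$ is closed, $c$ is good.

Proposition 2.1(b) now shows that $\mathcal R$ contains the closure of $M\setminus\overline W$.

A point of $W$ with $y\notin K$ leaves $\overline W$ under every model, so it lies in $\mathcal R$. By closedness, so do the points with $y\in\partial K$. Points with $1/2<|y|\le1$ in the outer parts $1<|t|<2$ and $1<|t-6|<2$ of the collars also leave $\overline W$, in one time direction. Hence they lie in $\mathcal R$.

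Apart from a nowhere dense set and the region covered by Proposition 4.1, two regions remain.

- *$y\in K\setminus\{0\}$, with $|t|<1$ or $|t-6|<1$.* For every model, moving $y$ radially to $\partial K$ gives a link whose last segment lies in $\mathcal R$.
- *$0<|y|<1/2$ and $7<t<11$.* Moving $y$ radially to $\partial B_0$ gives a link. Its last segment meets the closure of $M\setminus\overline W$ at $t=9$.

Proposition 5.3 and the invariance of $R(X)$ cover both regions. ∎

Translating $t$ by $6$ exchanges the roles of $N_+$ and $N_-$, and Proposition 2.1(b) is symmetric. So Proposition 6.1 also holds with the two signs exchanged.

Let $\mathcal C$ be the set of fields $\lambda h_*X$, where $X$ is a model, $h$ is a diffeomorphism and $\lambda>0$. Let $\mathcal A$ be its closure in the space of nonsingular fields. It is a nonempty Baire space.

**Minimality is generic in $\mathcal A$.** For a nonempty open $U\subset M$, let $\mathcal O(U)$ be the set of fields in $\mathcal A$ all of whose orbits meet $U$. It is open, by compactness of $M$.

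The maps $Y\mapsto\lambda h_*Y$ are homeomorphisms preserving $\mathcal C$. So, to prove that all the sets $\mathcal O(U)$ are dense, it suffices to show that each of them meets every open neighbourhood $\mathcal U$ of a model $X$.

By Proposition 6.1, there is $\lambda h_*X'\in\mathcal U$ such that every $X'$-orbit in $N_+$ meets $U'=h^{-1}(U)$. Since $N_+$ is compact, $X'$ has a neighbourhood $\mathcal U'$ such that, for $Y\in\mathcal U'$, we have $\lambda h_*Y\in\mathcal U$ and the $Y$-orbit of every point of $N_+$ meets $U'$.

Apply Proposition 6.1 to $X'$ with the signs exchanged. We obtain $Y=\lambda'h'_*X''\in\mathcal U'$, where $h'$ fixes $N_+$ and every $Y$-orbit in $h'(N_-)$ meets $U'$.

The set of points whose $Y$-orbit meets $U'$ is open and invariant. It contains $N_+\cup h'(N_-)=h'(N)$. By (M1) it is all of $M$. Thus $\lambda h_*Y\in\mathcal U\cap\mathcal O(U)$.

**Weak mixing is generic in $\mathcal A$.** Given nonempty open sets $U_1,\dots,U_4$, consider the open condition that, for some $t$,
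$$Y^t(U_1)\cap U_2\ne\emptyset\qquad\text{and}\qquad Y^t(U_3)\cap U_4\ne\emptyset .$$
Any field in $\mathcal A$ can be approximated by one in $\mathcal C\cap\bigcap_i\mathcal O(U_i)$. Perturb the underlying model so that $\alpha$ has rational slope. There are now two distinct closed orbits, each meeting all four sets.

A small time change near one of them makes their periods rationally independent. The product flow on these two circles is then minimal, so the condition holds. Hence the condition is dense.

**Conclusion.** Letting the open sets range over a countable base, we obtain a minimal, weakly mixing $C^\infty$ flow. Such a flow has no nonconstant continuous eigenfunction.

Fix $t\ne0$. If the time-$t$ map were not minimal, the flow translates of one of its minimal sets would be the fibres of a factor map onto a circle flow. That would give a nonconstant eigenfunction. So the time-$t$ map is minimal.

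Let $F$ be a nonzero continuous eigenfunction of the time-$t$ map. For each $s$, the function $(F\circ Y^s)/F$ is invariant under that map, hence constant. So $F$ is an eigenfunction of the flow, and is constant. A minimal homeomorphism with no nonconstant continuous eigenfunction is weakly mixing [KR].

This proves (1)⇒(3). The implication (3)⇒(2) is trivial, and (2)⇒(1) is Fuller's theorem. ∎

## 7. The corollaries

Corollary B holds because closed odd-dimensional manifolds have $\chi=0$.

*Proof of Corollary C.* We use Stepanoff's device of stopping a flow [Ox]. Take a minimal field $Y$, conjugated so that the points of $P$ lie on different orbits. Let $\Phi$ be the flow of $bY$, where $b\ge0$ is smooth and vanishes exactly on $P$. Its orbits in $M^*=M\setminus P$ are orbits or half-orbits of $Y$, so they are all dense.

*$\Phi$ is mixing.* Given nonempty open sets $U$ and $U'$, choose a $Y$-orbit segment from $U$ to $U'$ with a point of $P$ in its interior. Nearby parallel segments avoid $P$. Their $\Phi$-durations vary continuously, and tend to infinity as the segments approach the chosen one. Hence $\Phi^t(U)\cap U'\ne\emptyset$ for all large $t$. In particular $f=\Phi^1$ is mixing.

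*$f$ is minimal on $M^*$.* If $F\subset M^*$ is nonempty and closed with $f(F)=F$, then $\Phi^{[0,1]}(F)$ is closed and flow-invariant, so it equals $M^*$. Thus every such $F$ meets one fixed compact orbit segment of duration $1$. By Zorn's lemma there is a minimal such set $F_0$.

The flow translates of $F_0$ are equal or disjoint, and its stabilizer is a closed subgroup of $\mathbb R$ containing $\mathbb Z$. Suppose the stabilizer is $\frac1j\mathbb Z$. Then $\Phi^{[0,1/(2j)]}(F_0)$ is a proper closed $f$-invariant set. It has interior, because two of its translates cover $M^*$. This contradicts mixing. So the stabilizer is $\mathbb R$ and $F_0=M^*$.

For the last assertion, take $M=S^n$ and let $P$ have one or two points. ∎
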